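\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\def\map{\longrightarrow}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\St{\operatorname{St}}
\def\sr{\operatorname{sr}}
\def\Spec{\operatorname{Spec}}
\def\hofib{\operatorname{hofib}}
\DeclareMathOperator*{\hocolim}{hocolim}
\def\Int{{\mathbb Z}}
\def\ma{\mathfrak m}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}

\title[Non-stable $K$-functors in all degrees]{Non-stable $K$-functors of
commutative rings: centrality and homotopy invariance in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any commutative ring $R$ the elementary subgroup $E(n,R)$ is normal
in $\GL(n,R)$ for $n\ge 3$, and $K_2(n,R)$ is central in the Steinberg
group for $n\ge 4$. In higher degrees comparable results required $n$ to
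exceed the stable rank of $R$. We remove this restriction. For an
{\it arbitrary\/} commutative ring and $n\ge 3i+5$ we prove that
Volodin's group $K_i(n,R)$ obeys the local-global principle, is central,
and coincides with Quillen's group $\pi_iB\GL(n,R)^+$. For $n\ge 3i+8$
we prove that it is homotopy invariant on regular rings containing a
field and on smooth $\Int$-algebras. In particular, in this range the
$i$-th homology of $\SL(n,\Int[x_1,\ldots,x_m])$ is that of
$\SL(n,\Int)$, whatever the number of variables.
\end{abstract}

\maketitle


\section{Introduction}

In this paper we extend the basic structure theorems for $\GL(n,R)$ over
a commutative ring from $K_1$ and $K_2$ to all non-stable $K$-functors.
The bounds on $n$ that we obtain do not depend on the ring.
\par
More precisely, let $K_i(n,R)$ be Volodin's non-stable $K$-functors.
The first two of them are $\GL(n,R)/E(n,R)$ and the kernel of
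$\St(n,R)\map E(n,R)$. We prove that for an {\it arbitrary\/} commutative
ring $R$ and $n\ge 3i+5$ the Steinberg group acts trivially on
$K_i(n,R)$, and that
$$ K_i(n,R)\cong\pi_iB\GL(n,R)^+. $$
\noindent
Further, if $R$ is a regular ring containing a field, or a smooth
$\Int$-algebra, and $n\ge 3i+8$, then
$$ K_i(n,R[x])=K_i(n,R),\qquad H_i(\GL(n,R[x]))=H_i(\GL(n,R)). $$
\noindent
Exact statements are given in \S~4. For smooth algebras over a field
it follows that in this range $K_i(n,R)$ is computed by unstable motivic
homotopy theory.
\par
For $n$ large as compared with the stable rank of $R$, such results are
contained in, or follow from, the stability theorems of Andrei Suslin
\cite{Suslin_stability}. Much of the structure theory of linear groups
over rings is concerned with what survives {\it below\/} the stable range.
For $i=1$ the answer is given by Suslin's normality theorem and his
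solution of the $K_1$-analogue of Serre's problem \cite{Suslin}, extended
to regular rings by Ton Vorst and Anastasia Stavrova
\cite{Vorst,Stavrova}. The standard commutator formulas belong to this
level. For $i=2$ one has the centrality theorem of Wilberd van der Kallen
\cite{vdK_another} and the results of Marat Tulenbaev \cite{Tulenbaev}
on polynomial rings. These were taken much further by Andrei Lavrenov,
Sergei Sinchuk and Egor Voronetsky \cite{Voronetsky,LSV,LSV_A1}, see also
\cite{Bhaumik} for recent work on Laurent polynomials.
\par
For $i\ge 3$ we know of no earlier result of this kind that is uniform in
the dimension of $R$. Outside the stable range, homotopy invariance of
homology was established for one variable over a field, by Christophe
Soul\'e \cite{Soule} (finite fields, away from the characteristic) and by
Kevin Knudson \cite{Knudson} (infinite fields). Some assumptions on $n$
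and on $R$ are unavoidable. Matthias Wendt \cite{Wendt} showed that
homotopy invariance of $H_2$ fails for $n=3$, and by Victor Gerasimov
\cite{Gerasimov} even normality fails over general associative rings.
\par
Our starting point is {\it unrelativisation\/}, as developed by Nikolai
Vavilov and Zuhong Zhang \cite{VZ}. Its simplest instance says that for
an ideal $J=J^2$ the relative group $E(n,R,J)$ equals $E(n,J)$, and thus
does not depend on $R$, see \cite{VZ}, Lemma~3. We prove such a statement
in all degrees, for ideals generated by the successive square roots of a
non-zero-divisor. This is enough to make localisation work.
\par
In degrees $1$ and $2$ facts of this sort are checked by calculations
with generators and relations. We replace these calculations by the
following observation. Up to dimension $c$, the Volodin space of any ring
is glued from the Volodin spaces of polynomial rings in at most $c$
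variables, {\it regardless of $n$\/}. For large $n$ these few polynomial
rings are in the stable range, even though $R$ is not. Thus, all the
identities we need are supplied by excision in stable $K$-theory.
\par
The idea of calculating in a universal ring is borrowed from the
universal localisation of Alexei Stepanov \cite{Stepanov}, and our ideals
play the role of Voronetsky's pro-rings \cite{Voronetsky}. The way from
there to homotopy invariance follows the plan of Daniel Quillen, Suslin,
Hartmut Lindel and Vorst \cite{Quillen,Suslin,Lindel,Vorst}. It requires
one more new ingredient, a homological substitute for the Horrocks
theorem.
\par
In \S~2 we collect the homotopy theory we use, and in \S~3 the known
facts on Volodin spaces and polynomial rings. In \S~4 we state the main
theorems and deduce them from two key lemmas. The first of these is
proved in \S~5, and the second one in \S\S~6--7. In \S~8 we record the
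comparison with motivic homotopy theory and pose some problems.


\section{Homotopy colimits}

Spaces are simplicial sets, sets are regarded as discrete spaces,
homotopy colimits are unpointed, and homology has integer coefficients.
A map is {\it $k$-connected\/} if it is bijective on $\pi_j$ for $j<k$
and surjective on $\pi_k$, for all base points. For $k<0$ this is no
condition. If $f$ and $g\circ f$ are $k$-connected, then so is $g$.

\begin{lemma}\label{hocolim}
{\rm (a)} A homotopy colimit of $k$-connected maps is $k$-connected.
A map of simplicial spaces that is $(k-q)$-connected in each degree $q$
has $k$-connected realisation.
\par
{\rm (b)} For a diagram of spaces over a fixed base, homotopy fibres
commute with the homotopy colimit.
\par
{\rm (c)} Let $Y_\iota\map X_\iota$ be a map of diagrams of pointed
connected spaces, with connected homotopy fibres $W_\iota$. Assume that
all transition maps $W_\iota\map W_{\iota'}$ are bijective on $\pi_j$ for
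$j\le d$. Then the same holds for the maps
$$ W_\iota\map\hofib(\hocolim Y\map\hocolim X). $$
\end{lemma}
\begin{proof}
Items (a) and (b) are standard, see \cite{ERW}, Lemma~2.4, and
\cite{Puppe}. For (c), let $Y_\iota\map Y'_\iota\map X_\iota$ be the
fibrewise Postnikov truncation that kills $\pi_jW_\iota$ for $j>d$. All
transition squares of $Y'\map X$ are homotopy cartesian. By Puppe's
theorem \cite{Puppe}, the homotopy fibre of $\hocolim Y'\map\hocolim X$
is the truncation of $W_\iota$. But $\hocolim Y\map\hocolim Y'$ is
$(d+1)$-connected by (a).
\end{proof}

The following form of the usual comparison with the plus-construction
will be used twice.

\begin{lemma}\label{plus}
Let $G$ be a perfect group, $i\ge 2$, and let $V\map Z\map BG$ be a
fibration sequence of connected spaces. Assume that $\pi_1Z$ acts
trivially on $\pi_jV$ for $j<i$, and that $\widetilde H_j(Z)=0$ for
$j\le i$. Then there are natural isomorphisms
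$$ \pi_{j-1}V\cong\pi_jBG^+,\qquad 2\le j\le i. $$
\end{lemma}
\begin{proof}
The space $Z^+$ is $i$-connected. Thus,
$\pi_{j-1}\hofib(Z^+\map BG^+)=\pi_jBG^+$, which gives natural maps
$\pi_{j-1}V\map\pi_jBG^+$.
\par
Let $V'\map Z'\map BG$ be obtained by killing $\pi_jV$ for $j\ge i$.
By assumption, $Z'\map BG$ is a finite tower of principal fibrations,
classified by cohomology classes with constant coefficients. Such classes
descend along acyclic maps, and a pullback of an acyclic map is acyclic.
Going up the tower, we see that $Z'$ is pulled back from a fibration
$V'\map Y\map BG^+$, with $Z'\map Y$ acyclic. Since $Z\map Z'$ is
$i$-connected, $\widetilde H_j(Y)=0$ for $j\le i$. The group $\pi_1Y$ is
a quotient of the abelian group $\pi_1V$, so that $Y$ is $i$-connected.
The map $Z\map Y$ factors through $Z^+$, and the exact sequence of
$V'\map Y\map BG^+$ shows that the above maps are bijective.
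\end{proof}

We also use the following remark. Suppose that a map of connected spaces
admits a retraction and is bijective on $\pi_j$ for $j\le i$. Then it is
bijective on $H_j$ for $j\le i$, being $i$-connected and split.


\section{Volodin spaces}

From now on all rings are commutative. We write $e$ for the identity
matrix and $t_{ab}(r)$ for elementary transvections, while $x_{ab}(r)$
are the corresponding generators of $\St(n,R)$.
\par
For a partial order $\sigma$ on $\{1,\ldots,n\}$, let $T^\sigma(R)$ be
the group generated by all $t_{ab}(r)$ with $a<_\sigma b$. The union
$$ X(n,R)=\bigcup_\sigma BT^\sigma(R)\subseteq B\GL(n,R) $$
\noindent
is equivalent to $\hocolim_\sigma BT^\sigma(R)$, since
$T^\sigma\cap T^\tau=T^{\sigma\cap\tau}$. Let $V(n,R)$ be the principal
$\GL(n,R)$-covering of $X(n,R)$ given by this inclusion. Following
\cite{Volodin,Suslin_stability}, one sets
$$ K_i(n,R)=\pi_{i-1}V(n,R). $$
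\noindent
For $n\ge 3$ one has $\pi_1X(n,R)=\St(n,R)$. Thus, $K_2(n,R)$ is the
usual subgroup of $\pi_1X(n,R)$, whereas $K_i(n,R)=\pi_{i-1}X(n,R)$ for
$i\ge 3$. In particular, $\St(n,R)$ acts on $K_i(n,R)$, and for $i=2$
this action is conjugation. All these functors commute with direct
limits of rings. We write them multiplicatively.
\par
Suppose that $b$ covers $a$ in $\sigma$, and let $\sigma'$ be the partial
order obtained by deleting this pair. Then
$T^\sigma(R)=T^{\sigma'}(R)\rtimes t_{ab}(R)$. Hence, naturally in $R$,
\begin{equation}\label{bar}
BT^\sigma(R)\simeq\big|\,[q]\mapsto R^q\times BT^{\sigma'}(R)\,\big|,
\end{equation}
where the right hand side is the bar construction for the action of
$t_{ab}(R)$.
\par
The next lemma combines the main results of \cite{Suslin_stability}.
Recall that a Noetherian ring has stable rank $\sr(R)\le\dim(R)+1$, and
that bounds on the stable rank pass to direct limits.

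\begin{lemma}\label{stab}
{\rm (a)} The map $K_i(n,R)\map K_i(n+1,R)$ is bijective for
$n\ge\sr(R)+i$. The limit is naturally isomorphic to Quillen's $K_i(R)$.
\par
{\rm (b)} For any ring, $\widetilde H_j(X(n,R))=0$ when $n\ge 2j+1$.
\end{lemma}

Now we describe the ideals to be unrelativised. Set
$$ \Lambda=\Int[\omega_0,\omega_1,\omega_2,\ldots]/
(\omega_{r+1}^2-\omega_r,\ r\ge 0). $$
\noindent
We call a $\Lambda$-algebra $C$ {\it admissible\/} if $\omega_0$ is not a
zero-divisor in $C$. In this case we put
\begin{equation}\label{J}
J(C)=\bigcup_r\omega_rC\cong
\varinjlim\big(C\xrightarrow{\omega_1}C\xrightarrow{\omega_2}C
\map\cdots\big).
\end{equation}

\begin{lemma}\label{exc}
Let $C$ be admissible, $J=J(C)$, and let $S\map C$ be a ring
homomorphism. Then for all $i\ge 1$ the natural map
$$ \ker\big(K_i(\Int\oplus J)\map K_i(\Int)\big)\map
\ker\big(K_i(S\oplus J)\map K_i(S)\big) $$
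\noindent
is bijective.
\end{lemma}
\begin{proof}
The direct limit in \eqref{J} does not change when $C$ is replaced by
$\Int\oplus J$. Thus, $J$ is flat over $\Int\oplus J$. Since also
$J=J^2$, one has $\operatorname{Tor}_p^{\Int\oplus J}(\Int,\Int)=0$ for
all $p>0$. By \cite{Suslin_excision}, this implies that $J$ satisfies
excision in $K$-theory.
\end{proof}

Finally, we need three classical facts on polynomial rings. The first one
is due to Quillen and Suslin, in the localised form of Roitman and Vorst,
see \cite{Lam,Suslin,Vorst}. The second one is obtained by iterating
Suslin's lemma, by which the height of an ideal does not drop on passing
to the ideal of leading coefficients, see \cite{Lam}, \S~III.3. The third
one is Lindel's lemma \cite{Lindel}, with its extension to mixed
characteristic \cite{Dutta}.

\begin{lemma}\label{poly}
Let $D$ be a field or a Dedekind domain.
\par
{\rm (a)} Let $L$ be a local ring of a polynomial ring over $D$. Then
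finitely generated projective $L[t]$-modules are free, and
$\SL(k,L[t])=E(k,L[t])$ for $k\ge 3$.
\par
{\rm (b)} An ideal of height $\ge 2$ in a polynomial ring over $D$
contains a polynomial whose lexicographically leading coefficient is $1$.
\par
{\rm (c)} Assume that all residue fields of $D$, including the field of
fractions, are perfect. Let $R$ be a local ring of a smooth $D$-algebra,
$\dim(R)\ge 2$. Then there are a subring $L\subseteq R$, which is a local
ring of a polynomial ring over a field or a discrete valuation ring, and
an element $0\neq h\in L$, not invertible in $R$, with $L/hL=R/hR$.
\end{lemma}


\section{Main theorems}

Our first result is the local-global principle.

\begin{theorem}\label{LG}
Let $R$ be any commutative ring, $i\ge 2$ and $n\ge 3i+5$. Let
$\alpha\in K_i(n,R[x])$ be such that $\alpha(0)=1$. If $\alpha$ is
trivial in $K_i(n,R_\ma[x])$ for every maximal ideal $\ma$ of $R$, then
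$\alpha=1$.
\end{theorem}

The second one is the analogue of normality of $E(n,R)$ and centrality of
$K_2(n,R)$. The plus-construction is taken with respect to $E(n,R)$.

\begin{theorem}\label{central}
Let $R$ be any commutative ring, $i\ge 2$ and $n\ge 3i+5$. Then
$\St(n,R)$ acts trivially on $K_i(n,R)$, and there is a natural
isomorphism
$$ K_i(n,R)\cong\pi_iB\GL(n,R)^+=\pi_iBE(n,R)^+. $$
\end{theorem}

The third one is the $K_i$-analogue of Serre's problem.

\begin{theorem}\label{A1}
Let $R$ be a regular ring that contains a field, or is geometrically
regular over a Dedekind domain with perfect residue fields. Let $i\ge 1$
and $n\ge 3i+8$. Then $K_i(n,R[x])=K_i(n,R)$, and
$$ H_i(\GL(n,R[x]))=H_i(\GL(n,R)),\qquad H_i(E(n,R[x]))=H_i(E(n,R)). $$
\end{theorem}

These theorems follow from the next two lemmas. To state the first one,
let $C$ be admissible and $J=J(C)$. For a ring $S$ equipped with a
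homomorphism $S\map C/J$ we set
$$ S_J=S\times_{C/J}C,\qquad
W(S,C)=\hofib\big(X(n,S_J)\map X(n,S)\big). $$
\noindent
Thus, $J$ is an ideal of $S_J$ with quotient $S$, and $W(S,C)$ is the
relative Volodin space of level $J$. It is connected, since
$\St(n,S_J)\map\St(n,S)$ is onto.

\begin{lemma}\label{unrel}
Let $d\ge 1$ and $n\ge 3d+8$. Then for all $C$ and $S$ as above the map
$W(\Int,C)\map W(S,C)$ is bijective on $\pi_j$ for $j\le d$.
\end{lemma}

\begin{lemma}\label{horrocks}
Let $D$ be a field or a Dedekind domain, $i\ge 2$ and $n\ge 3i+8$. Assume
that $K_q(k,L[t])=K_q(k,L)$ whenever $L$ is a local ring of a polynomial
ring over $D$, $2\le q<i$ and $k\ge 3q+8$. Let $A=D[x_1,\ldots,x_m]$,
$m\ge 1$, and let $\xi\in H_i(\SL(n,A))$ vanish in $H_i(\SL(n+1,A))$.
\par
Then one can write $A=R[t]$, where $R$ is a polynomial ring over $D$ in
$m-1$ variables, in such a way that $\xi$ vanishes in
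$H_i(\SL(n,R_\ma[t]))$ for all maximal ideals $\ma$ of $R$.
\end{lemma}

We prove them in \S\S~5--7. The proof of Lemma~\ref{horrocks} uses
Theorem~\ref{central}, which depends only on Lemma~\ref{unrel}. In the
rest of this section we deduce the theorems, starting with the dilation
principle.

\begin{lemma}\label{dilation}
Let $d\ge 1$, $n\ge 3d+8$ and $F=\pi_dX(n,-)$. Let $s\in R$.
\par
{\rm (a)} If $\beta\in F(R[y])$ is trivial in $F(R_s[y])$ and
$\beta(0)=1$, then $\beta(s^My)=1$ for some $M$.
\par
{\rm (b)} If $\beta\in F(R_s[y])$ and $\beta(0)=1$, then $\beta(s^My)$
comes from $F(R[y])$ for some $M$.
\end{lemma}
\begin{proof}
Take $C=R_s[y]\otimes\Lambda$ and $J=J(C)$. For $S=R$ and $S=R_s$ one has
$S_J=S\oplus J$, so that $\pi_dW(S,C)$ is the kernel $N(S)$ of
$F(S\oplus J)\map F(S)$. By Lemma~\ref{unrel}, the map $N(R)\map N(R_s)$
is bijective.
\par
The ring $R\oplus J$ is the union of the rings
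$R^{(r)}=R\oplus\omega_rR_s[y,\omega_r]$. In turn, $R^{(r)}$ is the
direct limit of copies of $R'=R\oplus uR[y,u]$ under $u\mapsto su$. The
$l$-th copy, $l\ge 0$, is mapped to $R^{(r)}$ by $u\mapsto\omega_r/s^l$.
\par\smallskip
$\bullet$ In (a), the element $\beta(y\omega_0)\in N(R)$ is trivial in
$N(R_s)$, and thus already in some $F(R^{(r)})$. It is the image of
$\beta(yu^{2^r})$ from the $0$-th copy of $F(R')$. Hence
$\beta(y(s^lu)^{2^r})=1$ for some $l$, and we set $u=1$.
\par\smallskip
$\bullet$ In (b), the element $\beta(y\omega_0)\in N(R_s)$ comes from
$N(R)$. Hence for some $r$ and $l$ there is an element
$\beta'(y,u)\in F(R')$ such that
$\beta'(y,\omega_r/s^l)=\beta(y\omega_0)$ in $F(R_s[y,\omega_r])$.
Now set $\omega_r=s^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LG}]
We repeat Quillen's argument \cite{Quillen}. The elements $a\in R$ such
that $\alpha(x+ay)=\alpha(x)$ in $K_i(n,R[x,y])$ form an ideal. Given
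$\ma$, choose $s\notin\ma$ such that $\alpha$ is trivial over $R_s[x]$.
Apply Lemma~\ref{dilation}(a), with $d=i-1$, to the ring $R[x]$ and to
$\beta(y)=\alpha(x+y)\alpha(x)^{-1}$. We see that our ideal contains a
power of $s$. Thus, it is the whole ring, and $\alpha(y)=\alpha(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{central}]
Take $\gamma\in K_i(n,R)$ and $a\neq b$, and set
$$ \alpha(x)={}^{x_{ab}(x)}\gamma\cdot\gamma^{-1}\in K_i(n,R[x]). $$
\noindent
By Lemma~\ref{stab}(a), over $R_\ma$ the class $\gamma$ comes from the
copy of $X(n-2,R_\ma)$ on the indices distinct from $a,b$. Direct sum of
matrices gives a map
$$ X(2,R_\ma[x])\times X(n-2,R_\ma[x])\map X(n,R_\ma[x]), $$
\noindent
and the loop $x_{ab}(x)$ lies in the first factor. Thus, $\alpha$ is
trivial over every $R_\ma[x]$. By Theorem~\ref{LG} it is trivial, and
specialising $x$ we get the first claim.
\par
Since this applies to $K_2,\ldots,K_i$, the second claim follows from
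Lemma~\ref{stab}(b) and Lemma~\ref{plus}, applied to
$X(n,R)\map BE(n,R)$.
\end{proof}

For Theorem~\ref{A1} we need one more consequence of Lemma~\ref{unrel}.

\begin{lemma}\label{patch}
Let $i\ge 2$ and $n\ge 3i+8$. Let $L\subseteq R$ be rings, and let
$h\in L$ be a non-zero-divisor of $R$ with $L/hL=R/hR$. Then any
$\gamma\in K_i(n,R)$ that is trivial in $K_i(n,R_h)$ comes from
$K_i(n,L)$.
\end{lemma}
\begin{proof}
Let $\widetilde R=\varinjlim_N\prod_{l\ge N}R$ be the ring of germs of
sequences in $R$, and define $\widetilde L$ likewise. The germs
$\omega_r=(h^{2^{l-r}})_{l\ge r}$ make $\widetilde R$ and
$\widetilde R_h$ admissible $\Lambda$-algebras. Each $\omega_r$ is
divisible by all powers of $h$, so that
$J(\widetilde R)=J(\widetilde R_h)$. The same holds for $\widetilde L$.
Since $L/h^kL=R/h^kR$ for all $k$, the rings
$\widetilde L/J(\widetilde L)$ and $\widetilde R/J(\widetilde R)$
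coincide. Call this ring $Q$.
\par
For an $L$-algebra $S$ write $\Phi(S)=\hofib(X(n,S)\map X(n,S_h))$. The
homotopy fibre of $\Phi(\widetilde R)\map\Phi(Q)$ is that of
$W(Q,\widetilde R_h)\map W(Q_h,\widetilde R_h)$. It is $(i-1)$-connected
by Lemma~\ref{unrel} with $d=i$. The same applies to $\widetilde L$, and
therefore
$$ \pi_{i-1}\Phi(\widetilde L)\cong\pi_{i-1}\Phi(Q)\cong
\pi_{i-1}\Phi(\widetilde R). $$
\par
The image of $\gamma$ in $\pi_{i-1}X(n,\widetilde R)$ lifts to
$\pi_{i-1}\Phi(\widetilde R)$. Hence it comes from
$\pi_{i-1}X(n,\widetilde L)$. This happens already over the products
$\prod_{l\ge N}$ for some $N$. Projecting to one factor, we see that
$\gamma$ comes from $\pi_{i-1}X(n,L)$. For $i=2$ this preimage belongs to
$K_2(n,L)$, because $L\subseteq R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
For $K_1$ the result is known \cite{Vorst,Stavrova}. The claims about
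$H_i$ follow from those about $K_1,\ldots,K_i$, by Theorem~\ref{central}
and the remark at the end of \S~2. Thus, we only have to consider $K_i$
for $i\ge 2$.
\par
Let $D$ be a field or a Dedekind domain. In the first two items we prove
homotopy invariance for all localisations of polynomial rings over $D$,
by induction on $i$.
\par\smallskip
$\bullet$ Let $A=D[x_1,\ldots,x_m]$. We show by induction on $m$ that
$K_i(n,A)\map K_i(n+1,A)$ is injective. For $m=0$ this is
Lemma~\ref{stab}(a). Let $m\ge 1$, let $\alpha$ be in the kernel, and let
$\xi\in H_i(\SL(n,A))$ be its Hurewicz image, defined by
Theorem~\ref{central}. Write $A=R[t]$ as in Lemma~\ref{horrocks}. By
induction on $m$, one has $\alpha(0)=1$ in $K_i(n,R)$.
\par
Fix $\ma$, and set $Y=BE(n,R_\ma[t])^+$ and $Y_0=BE(n,R_\ma)^+$. These
spaces are simply connected, $Y_0$ is a retract of $Y$, and by induction
on $i$ the pair $(Y,Y_0)$ is $(i-1)$-connected. By the Hurewicz theorem,
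$$ \ker(\pi_iY\map\pi_iY_0)\cong\pi_i(Y,Y_0)\cong H_i(Y,Y_0). $$
\noindent
Now, $H_i(Y)=H_i(\SL(n,R_\ma[t]))$ by Lemma~\ref{poly}(a), and $\xi$
vanishes in this group. Thus, $\alpha$ is trivial over $R_\ma[t]$, and
$\alpha=1$ by Theorem~\ref{LG}.
\par
It follows that $K_i(n,A)$ embeds into the stable group
$K_i(A)=K_i(D)=K_i(n,D)$. Hence $K_i(n,A)=K_i(n,D)$.
\par\smallskip
$\bullet$ Let $0\neq s\in A$, and let $\beta\in K_i(n,A_s[y])$,
$\beta(0)=1$. By Lemma~\ref{dilation}(b), some $\beta(s^My)$ comes from
$K_i(n,A[y])=K_i(n,A)$. For $i=2$ we use here that $A\subseteq A_s$.
Thus, $\beta(s^My)$ is constant, and so trivial. Since $y\mapsto s^My$ is
an automorphism of $A_s[y]$, we get $\beta=1$. Passing to direct limits,
we complete the induction on $i$.
\par\smallskip
$\bullet$ Now let $D$ be as in Lemma~\ref{poly}(c), and let $R$ be a
local ring of a smooth $D$-algebra. We argue by induction on $\dim(R)$.
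When $\dim(R)\le 1$, both $R$ and $R[x]$ are in the stable range.
Otherwise choose $L$ and $h$ as in that lemma, and take
$\alpha\in K_i(n,R[x])$ with $\alpha(0)=1$. The local rings of $R_h$ have
smaller dimension, so that $\alpha$ is trivial over $R_h[x]$ by
Theorem~\ref{LG}. By Lemma~\ref{patch}, it comes from
$K_i(n,L[x])=K_i(n,L)$. Hence $\alpha=1$.
\par\smallskip
$\bullet$ By Theorem~\ref{LG}, the result now holds for all smooth
algebras over such $D$. Any ring in the statement is geometrically
regular either over a prime field, or over a Dedekind domain of
characteristic $0$ with perfect residue fields. By Popescu's theorem
\cite{Popescu}, it is a direct limit of smooth algebras over that base.
\end{proof}


\section{Unrelativisation}

In this section we prove Lemma~\ref{unrel}. The following lemma is the
source of all our uniform bounds, since its conclusion does not involve
$n$.

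\begin{lemma}\label{small}
Let $R_\iota$ be a diagram of rings, with compatible homomorphisms to a
ring $R$. Assume that $\hocolim_\iota R_\iota^a\map R^a$ is an
equivalence for $0\le a\le c$. Then for all $n$ the map
$$ \hocolim_\iota X(n,R_\iota)\map X(n,R) $$
\noindent
is $c$-connected.
\end{lemma}
\begin{proof}
We claim that for every partial order $\sigma$ and every $a\ge 0$ the map
$$ \hocolim_\iota\big(R_\iota^a\times BT^\sigma(R_\iota)\big)\map
R^a\times BT^\sigma(R) $$
\noindent
is $(c-a)$-connected. We use induction on the number of pairs in
$\sigma$. If there are none, this is the hypothesis for $a\le c$, and is
vacuous for $a>c$. Otherwise, by \eqref{bar} our map is the realisation
of a map of simplicial spaces, which in degree $q$ is the corresponding
map for $\sigma'$ and $a+q$. The latter is $(c-a-q)$-connected, and
Lemma~\ref{hocolim}(a) proves the claim. Now set $a=0$ and take the
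homotopy colimit over $\sigma$.
\end{proof}

For an algebra $R$ over a ring $k$, let $\mathcal P_c(R/k)$ be the
category of $k$-algebra homomorphisms $P=k[y_1,\ldots,y_b]\map R$, where
$0\le b\le c$. Morphisms are all $k$-algebra homomorphisms over $R$. Then
\begin{equation}\label{yoneda}
\hocolim_{P\in\mathcal P_c(R/k)}P^a\simeq R^a,\qquad 0\le a\le c.
\end{equation}
Indeed, a point of $R^a$ is a homomorphism $k[y_1,\ldots,y_a]\map R$. The
part of the homotopy colimit over this point is the nerve of the category
of its factorisations through objects of $\mathcal P_c(R/k)$, and this
category has an initial object.

\begin{proof}[Proof of Lemma \ref{unrel}]
We first take both $S$ and $C$ small, then let $C$ be arbitrary, and
finally let $S$ be arbitrary.
\par\smallskip
$\bullet$ Let $S=\Int[x_1,\ldots,x_a]$ and
$C=(S\otimes\Lambda)[y_1,\ldots,y_b]$, where $a\le d+2$ and $b\le d+1$.
We show that $W(\Int,C)\map W(S,C)$ is bijective on $\pi_j$ for
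$j\le d+1$.
\par
The rings $\Int$, $S$, $\Int\oplus J$ and $S\oplus J$ are subrings of the
domain $C$, whose transcendence degree is at most $2d+4$. Their finitely
generated subrings have dimension at most $2d+5$, so that their stable
rank is at most $2d+6$. Since $n\ge 3d+8$, Lemma~\ref{stab}(a) shows that
for all four rings $K_j(n,-)=K_j(-)$ when $j\le d+2$.
\par
Let $K_j(S,J)$ be the kernel of $K_j(S\oplus J)\map K_j(S)$. Since
$S\oplus J\map S$ splits, $\pi_jW(S,C)=K_{j+1}(S,J)$ for
$2\le j\le d+1$, and there is an exact sequence
$$ 1\map K_2(S,J)\map\pi_1W(S,C)\map\GL(n,J)\map K_1(S,J). $$
\noindent
Here $\GL(n,J)$ is the principal congruence subgroup, which does not
depend on $S$. The same holds with $\Int$ instead of $S$, and it remains
to apply Lemma~\ref{exc}.
\par\smallskip
$\bullet$ Let $S$ be as above, and let $C$ be any admissible algebra. We
show that $W(\Int,C)\map W(S,C)$ is $(d+1)$-connected.
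\par
Lift $S\map C/J$ to a homomorphism $S\map C$. Then $S_J=S\oplus J$, and
$C$ is an algebra over $k=S\otimes\Lambda$. Let $P$ run over
$\mathcal P_{d+1}(C/k)$. By \eqref{J} and \eqref{yoneda}, the map
$\hocolim_PJ(P)^l\map J^l$ is an equivalence for $0\le l\le d+1$. Thus,
Lemma~\ref{small} shows that both for $S'=\Int$ and for $S'=S$ the map
$$ \hocolim_PX(n,S'\oplus J(P))\map X(n,S'\oplus J) $$
\noindent
is $(d+1)$-connected. This is a map over the fixed base $X(n,S')$. By
Lemma~\ref{hocolim}(b), both horizontal arrows in the square
$$ \begin{array}{ccc}
\hocolim_PW(\Int,P)&\map&W(\Int,C)\\
\downarrow&&\downarrow\\
\hocolim_PW(S,P)&\map&W(S,C)
\end{array} $$
\noindent
are $(d+1)$-connected. So is the left arrow, by the previous item and
Lemma~\ref{hocolim}(a). Hence so is the right one.
\par\smallskip
$\bullet$ Finally, let $S$ and $C$ be arbitrary, and let $P$ run over
$\mathcal P_{d+2}(S/\Int)$. Since $P_J=P\times_SS_J$, we can pull
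\eqref{yoneda} back along $S_J^a\map S^a$. This gives
$\hocolim_PP_J^a\simeq S_J^a$ for $0\le a\le d+2$. By Lemma~\ref{small},
both horizontal arrows in the square
$$ \begin{array}{ccc}
\hocolim_PX(n,P_J)&\map&X(n,S_J)\\
\downarrow&&\downarrow\\
\hocolim_PX(n,P)&\map&X(n,S)
\end{array} $$
\noindent
are $(d+2)$-connected. Let $W'$ be the homotopy fibre of the left arrow.
Then $W'\map W(S,C)$ is $(d+1)$-connected.
\par
By the previous item, all maps $W(\Int,C)\map W(P,C)$ are bijective on
$\pi_j$ for $j\le d$. Hence so are all transition maps
$W(P,C)\map W(P',C)$. By Lemma~\ref{hocolim}(c), the same is true for
$W(\Int,C)\map W'$, which finishes the proof.
\end{proof}

At this point Theorems~\ref{LG} and~\ref{central} are completely proved.


\section{Affine groups}

For a subgroup $G\le\GL(k,R)$ and $p\ge 0$ we set
$$ G[p]=\left\{\begin{pmatrix} g&0\\ v&e\end{pmatrix}\ \Big|\
g\in G,\ v\in M(p,k,R)\right\}\le\GL(k+p,R). $$
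\noindent
Such groups will appear in \S~7 as stabilisers. Here we show that in our
range the block $v$ is invisible in homology, over any commutative ring.
\par
Fix $R$ and $p$. For a finite set $I$ of indices let $Z_I$ be the union
of the spaces $B(T^\sigma(R)[p])$ over all partial orders $\sigma$ on
$I$. The following is the affine version of Lemma~\ref{stab}(b). Its
last step is the doubling trick of Quillen and Suslin.

\begin{lemma}\label{acyclic}
One has $\widetilde H_j(Z_I)=0$ whenever $|I|\ge 2j+2$.
\end{lemma}
\begin{proof}
The subspaces $Z_{I'}$, $I'\subseteq I$, form a cube closed under
intersections. The total cofibre of their chain complexes computes
$H_*(Z_I,\partial Z_I)$, where $\partial Z_I$ is the union of all
$Z_{I'}$ with $I'\neq I$.
\par\smallskip
$\bullet$ First, $H_j(Z_I,\partial Z_I)=0$ for $2j<|I|$. Indeed, our cube
is the homotopy colimit of the cubes corresponding to the individual
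orders $\sigma$, and $T^\sigma[p]=T^\rho$ for an order $\rho$ on $I$ and
$p$ further indices. Let $T^\rho_{I'}$ be the part of $T^\rho$ supported
on $I'$ and these $p$ indices. It is enough to prove the following, for
any order $\rho$ and any $I_0\subseteq I$. The total cofibre of the cube
$$ I'\mapsto C_*(BT^\rho_{I'}),\qquad I_0\subseteq I'\subseteq I, $$
\noindent
has no homology in degrees less than $|I\setminus I_0|/2$.
\par
If $\rho$ has no pairs, the cube is constant, and this is clear.
Otherwise, delete a covering pair $(a,b)$ to get $\rho'$, and filter the
normalised chains of \eqref{bar} by the degree $q$. For $q=0$ we get the
same cube for $\rho'$. For $q\ge 1$ only those $I'$ contribute that
contain $\{a,b\}\cap I$. Thus, we get a direct sum of copies of the cube
for $\rho'$, with $I_0$ enlarged by at most two elements, shifted by $q$.
The claim follows by induction.
\par\smallskip
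$\bullet$ Next, if $|I'|<|I|$, then all injections $I'\map I$ induce the
same map in homology. It suffices to compare the inclusion with the
injection that moves one index $b$ to an unused index $h$. They differ by
conjugation by $t_{hb}(1)t_{bh}(-1)t_{hb}(1)$. Given an order $\sigma$ on
$I'$, adjoin $h$ as an incomparable twin of $b$. The resulting group is
normalised by each of the three factors, and together with any one of
them it lies in a group $T^\tau[p]$. Thus, the three standard conjugation
homotopies stay inside $Z_I$.
\par\smallskip
$\bullet$ Now we use induction on $j\ge 1$, and write $h_s=H_j(Z_I)$ for
$|I|=s$. Consider the spectral sequence of the cube,
$$ E^1_{rq}=\bigoplus_{|I\setminus I'|=r}\widetilde H_q(Z_{I'})
\Longrightarrow H_{r+q}(Z_I,\partial Z_I). $$
\noindent
For $s\ge 2j+2$ the terms with $q<j$ and $r+q=j+1$ vanish, and so does
the abutment in degree $j$. Thus, $E^2_{0j}=0$. By the previous item,
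$h_{s-1}\map h_s$ is onto, and permutations act trivially on $h_s$.
\par
For $s\ge 2j+3$ we get $E^2_{1j}=0$ in the same way, so that $h_s$ is the
cokernel of $E^1_{2j}\map E^1_{1j}$. All summands of $E^1_{1j}$ are
canonically isomorphic to $h_{s-1}$. By the previous item, the sum map
$E^1_{1j}\map h_{s-1}$ kills the image of $E^1_{2j}$. Hence
$h_{s-1}\map h_s$ has a left inverse. We see that $h_s$ is constant for
$s\ge 2j+2$.
\par\smallskip
$\bullet$ Finally, let $|I|\ge 2j+2$. Consider the homomorphisms
$$ \begin{pmatrix} g&0\\ v&e\end{pmatrix}\mapsto
\begin{pmatrix} g&0&0\\ 0&g&0\\ v&v&e\end{pmatrix},\qquad
\begin{pmatrix} g&0\\ v&e\end{pmatrix}\mapsto
\begin{pmatrix} g&0&0\\ 0&g&0\\ v&0&e\end{pmatrix}. $$
\noindent
They are conjugate by the block transvection $t_{12}(e)$, and give
homotopic maps $Z_I\map Z_{I\sqcup I}$. Both maps factor through
$Z_I\times Z_I$, and $H_j(Z_I\times Z_I)=H_j(Z_I)\oplus H_j(Z_I)$ by
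induction. Cancelling the first summands, we see that on $H_j$ the second
inclusion $Z_I\map Z_{I\sqcup I}$ factors through the map $v\mapsto 0$.
Thus, it factors through $H_j(X(|I|,R))$, which is zero by
Lemma~\ref{stab}(b). But this inclusion is bijective on $H_j$, so that
$H_j(Z_I)=0$.
\end{proof}

\begin{lemma}\label{affine}
Let $R$ be any commutative ring and $k\ge 3q+5$. Then for all $p$ the map
$H_q(E(k,R))\map H_q(E(k,R)[p])$ is bijective.
\end{lemma}
\begin{proof}
Both groups are perfect, so that we may assume $q\ge 2$. For $|I|=k$ the
map $Z_I\map B(E(k,R)[p])$ is the homotopy pullback of
$X(k,R)\map BE(k,R)$, and thus has the same homotopy fibre. By
Theorem~\ref{central} and Lemma~\ref{acyclic}, we can apply
Lemma~\ref{plus} to both maps. Hence $BE(k,R)^+\map B(E(k,R)[p])^+$ is
bijective on $\pi_j$ for $j\le q$. Since it admits a retraction, it is
bijective on $H_q$.
\end{proof}


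\section{Frames over polynomial rings}

In this section we prove Lemma~\ref{horrocks}. We keep its notation and
assumptions, and set $N=n+1$. A {\it frame\/} over a ring $B$ is a
sequence of columns in $B^N$ whose maximal minors generate $B$. Let
$U(B)$ be the semi-simplicial set whose $p$-simplices are the frames of
length $p+1$. Let $U(B)_{hG}$ be its homotopy orbit space under
$G=\SL(N,B)$. The subgroup $\SL(n,B)$ fixes the last basic column $e_N$,
which gives a map
$$ \theta_B:H_i(\SL(n,B))\map H_i(U(B)_{hG}). $$
\noindent
Lemma~\ref{horrocks} is the combination of the next two lemmas. The first
of them is the usual calculation from homological stability, compare
\cite{vdK_stability}. It makes no use of the connectivity of $U(B)$.

\begin{lemma}\label{inj}
Let $L$ be a local ring of a polynomial ring over $D$, and let $B=L[t]$.
Then $\theta_B$ is injective.
\end{lemma}
\begin{proof}
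First, $H_q(E(k,B))\map H_q(E(k+1,B))$ is bijective for $q<i$ and
$k\ge 3q+8$. Indeed, by the assumption of Lemma~\ref{horrocks} and
Theorem~\ref{central}, we may replace $B$ by $L$. But
$BE(k,L)^+\map BE(k+1,L)^+$ is bijective on $\pi_j$ for $j\le q+1$, by
Theorem~\ref{central} and Lemma~\ref{stab}(a).
\par
By Lemma~\ref{poly}(a), for $p\le n-3$ the group $G$ is transitive on
$p$-simplices, with stabiliser $E(n-p,B)[p+1]$. Consider the skeletal
spectral sequence of $U(B)_{hG}$. We need its terms with $q<i$,
$p+q\le i+2$, where
$$ n-p\ge 2i+q+6\ge 3q+8, $$
\noindent
and those with $q=i$, $p\le 1$. By Lemma~\ref{affine}, in all these cases
$$ E^1_{pq}=H_q(E(n-p,B)). $$
\noindent
Each face of the standard frame is moved to the standard one by a signed
permutation matrix from $G$ that centralises $E(n-p,B)$. Thus, all face
maps induce stabilisation. The differential $E^1_{pq}\map E^1_{p-1,q}$ is
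therefore zero for odd $p$, and is the stabilisation map for even $p$.
\par
It follows that $E^2_{0i}=H_i(\SL(n,B))$, and that $E^2_{pq}=0$ for
$p+q=i+1$, $q<i$. No non-zero differential enters $E_{0i}$, so that the
edge map $\theta_B$ is injective.
\end{proof}

The ring $R_\ma[t]$ may have large stable rank. However, once the ideal
of minors contains a monic polynomial, unimodularity can be checked over
the Euclidean ring $(R/\ma)[t]$. This is the basis of the second lemma.

\begin{lemma}\label{position}
One can write $A=R[t]$, where $R$ is a polynomial ring over $D$ in $m-1$
variables, so that for every maximal ideal $\ma$ of $R$ and $B=R_\ma[t]$
the image of $\xi$ is killed by $\theta_B$.
\end{lemma}
\begin{proof}
By the assumption on $\xi$, there are a finite simplicial complex $K$ of
dimension $\le i+1$, a subcomplex $K_0$ and a map
$$ (K,K_0)\map(B\SL(N,A),B\SL(n,A)), $$
\noindent
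such that $\xi$ is the image of a class $\zeta\in H_i(K_0)$ vanishing in
$H_i(K)$. Up to homotopy this map is given by a cocycle
$g_{ab}\in\SL(N,A)$, defined for vertices $a,b$ of a common simplex,
which takes values in $\SL(n,A)$ on $K_0$. Let $\Gamma$ be the finite set
of its values. Any subdivision $(K',K'_0)$ inherits such a cocycle with
values in $\Gamma$, if we assign to each new vertex a vertex of its
carrier.
\par
By a {\it framing\/} of $K'$ over an $A$-algebra $B$ we mean a choice of
columns $v_a\in B^N$, one for each vertex, with the following property.
For each simplex $\{a_0,\ldots,a_r\}$ the sequence
\begin{equation}\label{frame}
(v_{a_0},\ g_{a_0a_1}v_{a_1},\ \ldots,\ g_{a_0a_r}v_{a_r})
\end{equation}
is a frame, and if the simplex lies in $K'_0$, it remains a frame after
$e_N$ is put in front.
\par
Once the vertices are ordered, a framing gives an equivariant map from
the principal $G$-covering of $K'$ to $U(B)$, and thus a map
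$K'\map U(B)_{hG}$. The frames beginning with $e_N$ give a homotopy from
its restriction to $K'_0$ to the composite
$K'_0\map B\SL(n,B)\map U(B)_{hG}$. Since $\zeta$ vanishes in $H_i(K')$,
it is enough to construct a framing over each $R_\ma[t]$.
\par\smallskip
$\bullet$ We start with the choice of variables. Let $r\le i+1$, let
$\gamma=(g_0,\ldots,g_r)\in\Gamma^{r+1}$, and let $z_0,\ldots,z_r$ be
columns of indeterminates. Consider the ideal of $A[z_0,\ldots,z_r]$
generated by the maximal minors of
$$ (e_N,\ g_0z_0,\ \ldots,\ g_rz_r). $$
\noindent
After an $A$-linear change of variables it becomes the ideal of maximal
minors of a generic $n\times(r+1)$ matrix, of height $n-r\ge 2$. Order
the variables by
$$ x_1<\ldots<x_m<z_{01}<\ldots<z_{0N}<z_{11}<\ldots<z_{rN}. $$
\noindent
By Lemma~\ref{poly}(b), our ideal contains a polynomial $f_\gamma$ with
leading coefficient $1$. The ideal is homogeneous in each column $z_j$,
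and we may assume the same of $f_\gamma$.
\par
Set $t=x_1$ and $R=D[x_2-t^M,x_3-t^{M^2},\ldots,x_m-t^{M^{m-1}}]$. For
large $M$, the coefficient of the leading $z$-monomial in each of the
finitely many $f_\gamma$ is monic in $t$. Hence there is a constant
$\nu$ with the following property, for every $\ma$. Let
$M_{01},\ldots,M_{0N},M_{11},\ldots,M_{rN}$ be integers, the first one at
least $\nu$, and each next one at least $\nu$ times the preceding one.
Substitute for $z_{jl}$ any monic polynomials in $R_\ma[t]$ of degrees
$d_j+M_{jl}$. Then $f_\gamma$ becomes monic in $t$. Here the $d_j$ are
arbitrary, since by homogeneity they contribute equally to all monomials.
\par\smallskip
$\bullet$ Now fix $\ma$, and let $\kappa=R/\ma$. We construct a framing
over $\kappa[t]$. Consider the simplicial complex of unordered frames
over $\kappa[t]$. In it, the link of a frame of length $l\ge 0$ is
$(N-l-3)$-connected. For ordered frames this is \cite{vdK_stability},
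Theorem~2.6, and the unordered complex is a retract of the ordered one.
Thus, both this complex and the link of $e_N$ are weakly
Cohen--Macaulay of dimension at least $N-3\ge i+1$.
\par
By \cite{GRW}, Theorem~2.4, such complexes have the following property.
A simplicial map from the triangulated boundary of a disc of dimension
$\le i+1$ that is injective on each simplex extends to a map with the
same properties on some triangulation of the disc. Our cocycle is trivial
over each simplex of $K$. Thus, we can proceed simplex by simplex, first
over $K_0$, using the link of $e_N$, and then over the rest of $K$. We
get a subdivision $K'$ with a framing $\bar v_a$ over $\kappa[t]$.
\par\smallskip
$\bullet$ It remains to lift this framing to $B=R_\ma[t]$. We order the
vertices of $K'$, and modify and lift the columns $\bar v_a$ one after
another. Let $a$ be the current vertex. Up to multiplication by
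invertible matrices and reordering, the finitely many frames involving
$\bar v_a$ have the form $(\bar v_a,w_1,\ldots,w_l)$, where
$l+1\le i+3<N$. Take the column
$$ u=(t^{M_{a1}},\ldots,t^{M_{aN}})^{\top}, $$
\noindent
where each exponent is at least $\nu$, and at least $\nu$ times all
exponents chosen before. If these exponents grow fast enough, then $u$
lies outside the $\kappa(t)$-span of each of these frames. Thus, each
matrix $(\bar v_a,u,w_1,\ldots,w_l)$ has a non-zero maximal minor
$\delta\in\kappa[t]$.
\par
Lift $\bar v_a$ to a column $\tilde v_a\in B^N$. Choose a monic
$\lambda\in B$, of degree larger than those of all entries of
$\tilde v_a$, whose reduction is divisible by all the minors $\delta$. Set
$$ v_a=\tilde v_a+\lambda u, $$
\noindent
and replace $\bar v_a$ by the reduction of $v_a$. We still have a framing
over $\kappa[t]$. Indeed, modulo a prime divisor of $\delta$ the frame
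has not changed, while modulo any other prime the columns
$\bar v_a,u,w_1,\ldots,w_l$ were independent.
\par
At the end of this process, the entries of each $v_a$ are monic of
degrees $d_a+M_{al}$. Take a simplex $a_0<\ldots<a_r$, and let
$\mathfrak d$ be the ideal of maximal minors of \eqref{frame}, with $e_N$
put in front if the simplex lies in $K'_0$. Adjoining a column can only
decrease the ideal of maximal minors. Thus, in both cases $\mathfrak d$
contains the value of some $f_\gamma$, which is monic by the first item.
Hence $B/\mathfrak d$ is a finitely generated $R_\ma$-module. It vanishes
modulo $\ma$, so that $\mathfrak d=B$ by Nakayama's lemma. This means
that the $v_a$ form a framing over $B$.
\end{proof}

This completes the proof of Lemma~\ref{horrocks}, and with it the proof
of Theorem~\ref{A1}.


\section{Final remarks}

Theorem~\ref{A1} identifies the groups $K_i(n,R)$ of smooth algebras with
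objects of motivic homotopy theory. For $i=1,2$ see \cite{AHW,LSV_A1}.

\begin{theorem}
Let $R$ be a smooth algebra over a field, $i\ge 1$ and $n\ge 3i+8$. Then
$$ K_i(n,R)\cong
\big[S^{i-1}\wedge\Spec(R)_+,\ \GL_n\big]_{{\mathbb A}^1}. $$
\end{theorem}
\begin{proof}
Let $R[\Delta^\bullet]$ be the usual simplicial ring of polynomials. By
\cite{AHW}, the right hand side is $\pi_{i-1}\GL(n,R[\Delta^\bullet])$.
All simplicial groups $T^\sigma(R[\Delta^\bullet])$ are contractible, and
hence so is the realisation of $X(n,R[\Delta^\bullet])$. The realisation
of $V(n,R[\Delta^\bullet])$ is a principal bundle over it, and thus is
equivalent to $\GL(n,R[\Delta^\bullet])$. On the other hand, by
Theorem~\ref{A1} the maps $V(n,R)\map V(n,R[\Delta^q])$ are
$(i-1)$-connected, and for $q=0$ this map is the identity. By
Lemma~\ref{hocolim}(a), the realisation is $i$-connected.
\end{proof}

For instance, the affine quadric $x_1y_1+\ldots+x_my_m=1$ is a motivic
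sphere. Thus, for a fixed $n$, the groups $K_i(n,R)$ of these quadrics
contain unstable motivic homotopy groups of $\GL_n$ of arbitrarily large
weight.
\par\smallskip
Our bounds on $n$ are certainly not optimal, and for $i=1,2$ they are
weaker than the classical ones. The low degree cases, together with
\cite{Wendt}, suggest the following.

\begin{problem}
Do the local-global principle, centrality and homotopy invariance of
$K_i(n,R)$ hold for all $n\ge i+2$?
\end{problem}

In \S~5 commutativity is used only to ensure that free objects on few
generators have small stable rank. This breaks down for quasi-finite
rings, although for them the results in degrees $1$ and $2$ are known
\cite{Bak,Voronetsky}.

\begin{problem}
Extend Theorems~$\ref{LG}$ and~$\ref{central}$ to quasi-finite rings.
\end{problem}

The proof of Lemma~\ref{small} uses nothing but a filtration of unipotent
groups by root subgroups. One may therefore expect the same method to
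work for the other classical series.

\begin{problem}
Prove analogues of Theorems~$\ref{LG}$--$\ref{A1}$ for symplectic,
orthogonal and Bak's unitary groups.
\end{problem}


\begin{thebibliography}{99}

\bibitem{AHW} A.~Asok, M.~Hoyois, M.~Wendt, Affine representability
results in ${\mathbb A}^1$-homotopy theory, II: principal bundles and
homogeneous spaces, {\it Geom. Topol.} {\bf 22} (2018), 1181--1225.

\bibitem{Bak} A.~Bak, Nonabelian $K$-theory: the nilpotent class of $K_1$
and general stability, {\it $K$-Theory\/} {\bf 4} (1991), 363--397.

\bibitem{Bhaumik} C.~Bhaumik, Stability for $K_2$ functor of simply-laced
Chevalley groups over Laurent polynomial rings, arXiv:2611.37803.

\bibitem{Dutta} S.~P.~Dutta, A theorem on smoothness --- Bass--Quillen,
Chow groups and intersection multiplicity of Serre, {\it Trans. Amer.
Math. Soc.} {\bf 352} (2000), 1635--1645.

\bibitem{ERW} J.~Ebert, O.~Randal-Williams, Semisimplicial spaces,
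{\it Algebr. Geom. Topol.} {\bf 19} (2019), 2099--2150.

\bibitem{GRW} S.~Galatius, O.~Randal-Williams, Homological stability for
moduli spaces of high dimensional manifolds. I, {\it J. Amer. Math. Soc.}
{\bf 31} (2018), 215--264.

\bibitem{Gerasimov} V.~N.~Gerasimov, The group of units of a free product
of rings, {\it Mat. Sb.} {\bf 134} (1987), 42--65.

\bibitem{vdK_another} W.~van der Kallen, Another presentation for
Steinberg groups, {\it Indag. Math.} {\bf 39} (1977), 304--312.

\bibitem{vdK_stability} W.~van der Kallen, Homology stability for linear
groups, {\it Invent. Math.} {\bf 60} (1980), 269--295.

\bibitem{Knudson} K.~P.~Knudson, The homology of special linear groups
over polynomial rings, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 30}
(1997), 385--416.

\bibitem{Lam} T.~Y.~Lam, {\it Serre's problem on projective modules},
Springer, 2006.

\bibitem{LSV} A.~Lavrenov, S.~Sinchuk, E.~Voronetsky, Centrality of $K_2$
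for Chevalley groups: the pro-group approach, {\it Israel J. Math.}
{\bf 262} (2024).

\bibitem{LSV_A1} A.~Lavrenov, S.~Sinchuk, E.~Voronetsky, On the
${\mathbb A}^1$-invariance of $K_2$ modeled on linear and even orthogonal
groups, arXiv preprint, 2021.

\bibitem{Lindel} H.~Lindel, On the Bass--Quillen conjecture concerning
projective modules over polynomial rings, {\it Invent. Math.} {\bf 65}
(1981), 319--323.

\bibitem{Popescu} D.~Popescu, General N\'eron desingularization and
approximation, {\it Nagoya Math. J.} {\bf 104} (1986), 85--115.

\bibitem{Puppe} V.~Puppe, A remark on ``homotopy fibrations'',
{\it Manuscripta Math.} {\bf 12} (1974), 113--120.

\bibitem{Quillen} D.~Quillen, Projective modules over polynomial rings,
{\it Invent. Math.} {\bf 36} (1976), 167--171.

\bibitem{Soule} C.~Soul\'e, Chevalley groups over polynomial rings,
{\it Homological group theory}, London Math. Soc. Lecture Note Ser.
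{\bf 36}, 1979, 359--367.

\bibitem{Stavrova} A.~Stavrova, Chevalley groups of polynomial rings over
Dedekind domains, {\it J. Group Theory\/} {\bf 23} (2020), 121--132.

\bibitem{Stepanov} A.~Stepanov, Structure of Chevalley groups over rings
via universal localization, {\it J. Algebra\/} {\bf 450} (2016),
522--548.

\bibitem{Suslin} A.~A.~Suslin, On the structure of the special linear
group over polynomial rings, {\it Math. USSR Izv.} {\bf 11} (1977),
221--238.

\bibitem{Suslin_stability} A.~A.~Suslin, Stability in algebraic
$K$-theory, {\it Lecture Notes in Math.} {\bf 966}, Springer, 1982,
304--333.

\bibitem{Suslin_excision} A.~A.~Suslin, Excision in integer algebraic
$K$-theory, {\it Proc. Steklov Inst. Math.} {\bf 208} (1995), 255--279.

\bibitem{Tulenbaev} M.~S.~Tulenbaev, The Steinberg group of a polynomial
ring, {\it Math. USSR Sb.} {\bf 45} (1983), 139--154.

\bibitem{VZ} N.~Vavilov, Z.~Zhang, Multiple commutators of elementary
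subgroups: end of the line, arXiv:1910.14444.

\bibitem{Volodin} I.~A.~Volodin, Algebraic $K$-theory as an extraordinary
homology theory on the category of associative rings with unity,
{\it Math. USSR Izv.} {\bf 5} (1971), 859--887.

\bibitem{Voronetsky} E.~Voronetsky, Centrality of $K_2$-functor
revisited, arXiv:2004.08551.

\bibitem{Vorst} T.~Vorst, The general linear group of polynomial rings
over regular rings, {\it Comm. Algebra\/} {\bf 9} (1981), 499--509.

\bibitem{Wendt} M.~Wendt, On homotopy invariance for homology of rank two
groups, {\it J. Pure Appl. Algebra\/} {\bf 216} (2012), 2291--2301.

\end{thebibliography}

\end{document}
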